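\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Sm}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\Cy}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\sub}[1]{\bigskip\noindent{\it #1}\par\smallskip\noindent}

\title{\bf Divergence theorems in path space: completeness and essential self-adjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract}. Let $x$ be a possibly degenerate diffusion on a compact manifold. Bell constructed a family of admissible vector fields on the path space of $x$, assuming that the diffusion coefficients have constant rank and that their span contains the drift. We determine all adapted admissible vector fields, with neither assumption. For constant rank and arbitrary drift, we prove that fields of Bell's type generate the whole domain of the $L^2$ divergence operator, anticipating fields included. This is deduced from a stronger theorem: the Ornstein--Uhlenbeck operator of the path space is essentially self-adjoint on smooth cylindrical functions. The theorem covers Brownian motion on every compact Riemannian manifold and settles the uniqueness problems stated by Elworthy and Li. An example shows that H\"ormander's condition cannot replace constant rank.

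\section{Introduction}

Let $M$ be a compact manifold without boundary, carrying smooth vector fields $X_1,\dots,X_n$ and $V$. Given $o\in M$ and a Wiener process $w$ in $\R^n$, let $x$ solve the Stratonovich equation
\begin{equation}\label{sde}
dx_t=\sum_{i=1}^nX_i(x_t)\circ dw_i+V(x_t)dt,\qquad x_0=o,\quad t\in[0,T].
\end{equation}
Write $\gamma$ for the law of $x$ on the space $C_o(M)$ of continuous paths starting at $o$. We identify functions on $C_o(M)$ with $x$-measurable random variables. A {\it vector field} on $C_o(M)$ is a continuous, integrable, $x$-measurable process $\eta$ with $\eta_0=0$ and $\eta_t\in T_{x_t}M$. It acts on the algebra $\Cy$ of {\it test functions} $\Phi=\phi(x_{t_1},\dots,x_{t_m})$, $\phi$ smooth, by $\eta\Phi=\sum_l\partial_l\phi\cdot\eta_{t_l}$.

\begin{deff}
We call $\eta$ admissible if there is a function $\Div(\eta)\in L^2(\gamma)$ such that\footnote{In \cite{Bell} the divergence need only lie in $L^1$, but the divergences constructed there lie in $L^2$. We work in $L^2$ throughout.}
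\begin{equation}\label{ibp}
E[\eta\Phi]=E[\Phi\Div(\eta)],\qquad \Phi\in\Cy .
\end{equation}
\end{deff}

For Brownian motion, such fields go back to Bismut \cite{Bismut} and Driver \cite{Driver}. Elworthy, Le Jan and Li \cite{ELL} treated degenerate equations of {\it constant rank}, meaning that the span of $X_1(x),\dots,X_n(x)$ has constant dimension. Bell \cite[Theorem 3.1]{Bell} works with constant rank and with $V$ in this span. He associates an adapted admissible field with each Cameron--Martin path, by lifting the field to an infinitesimal Euclidean motion of the Wiener space. Sub-Riemannian versions appear in \cite{BFG,CGT}. \"Ust\"unel \cite{Ust} obtains integration by parts formulae for degenerate equations in Euclidean space by conditioning the Malliavin derivative on $x$.

These theorems give sufficient conditions for admissibility. Our subject is the converse: which other admissible fields are there? For adapted fields we give a complete list, for every equation (\ref{sde}).

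The anticipating case is deeper. Multiplying Bell's fields by test functions and adding gives what we call {\it elementary} fields. We ask whether every admissible field of finite energy is a limit of elementary fields, with convergence of the divergences. By duality, this asks whether the weak and strong Sobolev spaces of $\gamma$ coincide. Elworthy and Li \cite{EL,EL2} posed the latter question and related it to Markov uniqueness of the Ornstein--Uhlenbeck operator $L$ on $\Cy$. They list Markov uniqueness, and the stronger property of essential self-adjointness, as open problems, even for Brownian motion. Positive answers are known for Lie groups \cite{Aida} and, for Markov uniqueness, for equations without redundant noise \cite{EL}. We are not aware of a solution in general.

We prove that $L$ is essentially self-adjoint on $\Cy$ for {\it every} equation of constant rank. All these questions therefore have affirmative answers.

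The proof starts from Bell's lift, which extends $L$ to the Wiener space. The lift contains rotations, so it does not take values in the Cameron--Martin space. However, the rotation at time $t$ depends only on the past. After discretizing time, the diffusion associated with $L$ can therefore be solved one increment at a time, and its derivatives in the initial point can be bounded independently of the dimension. Realizing an Ornstein--Uhlenbeck process on path space through adapted rotations is an idea of Norris \cite{Norris}. Deducing uniqueness from smooth approximate solutions of the heat equation is a classical method; see \cite{LS,Eberle}.

The paper is arranged as follows. Section 2 collects background. Section 3 classifies the adapted admissible fields (Theorem \ref{adapted}). Section 4 contains the main result, Theorem \ref{main}, and its application to Riemannian path space. In Section 5 we show that all three assertions of Theorem \ref{main} fail for a Grushin diffusion on the torus.

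\section{Background material}

Embed $M$ in $\R^N$ and extend smooth functions on $M$ to compactly supported ones. With $X=[X_1\dots X_n]$, the It\^o form of (\ref{sde}) is $dx=Xdw+b\,dt$. Coefficients are evaluated at $x_t$, and $X'(\eta)$, $b'(\eta)$ denote derivatives in the direction $\eta$. A smooth function is {\it tempered} if its derivatives of all orders grow at most polynomially.

\sub{2.A Smooth Wiener functionals}
Let $H=L^2([0,T];\R^n)$, let $\mathcal F_t$ be the filtration of $w$, and let $D$ and $\delta$ be the Malliavin derivative and the Skorohod integral \cite{Nualart}. Consider finite-dimensional random fields $F_\sigma$ with a parameter $\sigma\in[0,T]^l$, where $l=0$ is allowed. We write $F\in\Sm$ if all the seminorms
$$
\Big(E\int_{[0,T]^l}\int_{[0,T]^j}|D^j_sF_\sigma|^p\,ds\,d\sigma\Big)^{1/p},\qquad j\ge0,\quad 2\le p<\infty,
$$
are finite. For each $l$ they define a Fr\'echet space. A {\it trigonometric polynomial} is a linear combination of sines and cosines of integrals $\int\la k,dw\ra$, with $k$ a dyadic step function.

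\begin{lem}\label{S}
(a) The following operations are continuous on $\Sm$: products, composition with tempered functions, $D$, and Lebesgue or Skorohod integration in a parameter.

(b) For each seminorm $\|\cdot\|$ there is $\epsilon>0$ such that $\|F\|\le C\|F\|_2^\epsilon$ on each bounded subset of $\Sm$. In particular, a bounded sequence that converges in $L^2$ converges in $\Sm$.

(c) If $F\in\Sm$ vanishes on an event, then so do $DF$ and $\delta F$.

(d) Trigonometric polynomials are dense among the random variables in $\Sm$. Finite sums $\sum\psi_lh_l$, with $\psi_l$ trigonometric polynomials and $h_l$ dyadic step functions, are dense among the $\R^n$-valued processes in $\Sm$.
\end{lem}

\pf Part (a) follows from H\"older's and Meyer's inequalities and the relation $D_s\delta u=u_s+\delta D_su$. For (b), the chaos expansion gives $\|D^jF\|_2^2\le C\|F\|_2(\|F\|_2+\|D^{2j}F\|_2)$, and we interpolate $L^p$ between $L^2$ and $L^{2p}$. Part (c) is in \cite[Section 1.3]{Nualart}.

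For (d), condition on the increments of $w$ over a dyadic partition and average the parameter over its intervals. This increases no seminorm, so by (b) the resulting approximations converge in $\Sm$. In finite dimensions, approximate first by functions in $C_c^\infty$ and then by Riemann sums of their Fourier integrals. \eop

Put $\mathfrak e=so(n)\times\R^n$. For an adapted $\mathfrak e$-valued process $a=(A,v)\in\Sm$, define
$$
R_aF=\delta(A^*DF)+\la v,DF\ra_H .
$$
This is the derivative along the tangent process $\int(A\,dw+v\,dt)$; see \cite{CM}.

\begin{lem}\label{R}
The operator $R_a$ obeys the chain rule, preserves $\mathcal F_t$-measurability, and satisfies $E[R_aF]=E[F\int_0^T\la v,dw\ra]$. For adapted $y\in\Sm$,
$$
R_a\int_0^ty\,dw=\int_0^t(R_ay)\,dw+\int_0^ty\,(A\,dw+v\,ds).
$$
\end{lem}

\pf Use $\delta(Fu)=F\delta u-\la DF,u\ra$. The second derivatives in $R_a\phi(F^1,\dots,F^m)$ then cancel, because $A$ is skew-symmetric. This is the chain rule. The next two assertions follow from the definition. The last holds for simple adapted $y$ by the product rule, and extends by Lemma \ref{S}(a),(b). \eop

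\sub{2.B Triangular systems}
Call a process $z=(z^0,\dots,z^l)$ {\it triangular} if $z^0=x$, the initial value is deterministic, and
$$
dz^r=\sum_{i=0}^n\big(M^r_i(x)z^r+p^r_i(z^0,\dots,z^{r-1})\big)dw_i,\qquad r\ge1 .
$$
Here $dw_0=dt$, the matrices $M^r_i$ are in $C_b^\infty$, and the $p^r_i$ are tempered. The usual estimates \cite[Section 2.2]{Nualart}, applied successively to the blocks, give
\begin{equation}\label{tri}
\|D^j_sz_t\|_p\le C,\qquad \|D^j_s(z_t-z_{t'})\|_p\le C|t-t'|^{1/2},
\end{equation}
the second provided that none of $s_1,\dots,s_j$ lies between $t'$ and $t$.

\begin{lem}\label{cut}
If $z$ is triangular, there is $\Lambda\in\Sm$ with $\sup_t|z_t-z_0|^4\le C\Lambda$.
\end{lem}

\pf Let $\Lambda_l$ be the sum of $|\Delta z|^4$ over the $2^l$ dyadic intervals of generation $l$. Then $\|\Lambda_l\|_2\le C2^{-l}$. In $D^j_s\Lambda_l$, at most $j$ intervals contain a point $s_i$. By (\ref{tri}) these contribute $O(1)$ in $L^p$, and the others contribute $O(4^{-l})$ each. So $(\Lambda_l)$ is bounded in $\Sm$. By Lemma \ref{S}(b), the series $\Lambda=\sum_{l\ge0}(l+1)^4\Lambda_l$ converges in $\Sm$. Finally, $\sup_t|z_t-z_0|\le\sum_l\Lambda_l^{1/4}\le C\Lambda^{1/4}$ by H\"older's inequality. \eop

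\sub{2.C Conditioning on the diffusion}
Let $\mathcal X_t$ be the completed filtration of $x$ and let $\Pi=E[\,\cdot\,|x]$. Denote by $X^+$ the Moore--Penrose inverse of $X$. Then $P=X^+X$ is the orthogonal projection onto $(\ker X)^\perp$. Both $X^+$ and $P$ are Borel on $M$, and they are smooth when the rank is constant. Set
\begin{equation}\label{B}
B_t=\int_0^tP\,dw=\int_0^tX^+(dx-b\,ds).
\end{equation}
This process is $\mathcal X_t$-adapted. The next lemma is known; see \cite{EY,ELL} and, for variable rank, \cite{Ust}.

\begin{lem}\label{filter}
(a) Every $F\in L^2(\gamma)$ has the form $E[F]+\int_0^T\la u,dB\ra$, with $u=Pu$ square-integrable and $\mathcal X_t$-predictable.

(b) If $y$ is square-integrable and $\mathcal F_t$-predictable, then $\Pi y_t$ is $\mathcal X_t$-measurable and $\Pi\int_0^ty\,dw=\int_0^t(\Pi y)\,dB$.

(c) For $k\in H$,
$$
\Pi\exp\Big(i\int\la k,dw\ra\Big)=\exp\Big(i\int\la k,dB\ra-\frac12\int|k-Pk|^2dt\Big).
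$$
\end{lem}

\pf If $F=\prod\phi_l(x_{t_l})$, then between consecutive $t_l$ the martingale $E[F|\mathcal F_t]$ is a smooth function of $t$, $x_t$ and the earlier $x_{t_l}$. It\^o's formula gives (a) for such $F$, and (a) follows by closure. Hence $E[F|\mathcal F_t]$ is $\mathcal X_t$-measurable for all $F\in L^2(\gamma)$, which implies the first claim in (b). The second follows by pairing both sides with the representation in (a). For (c), apply (b) to the linear equation satisfied by $\exp(i\int_0^t\la k,dw\ra)$. \eop

\section{Adapted vector fields}

In this section the smooth fields $X_1,\dots,X_n,V$ are arbitrary. Call $(S,u)$ a {\it control} if $S$ and $u$ are $\mathcal X_t$-predictable, take values in $so(n)$ and $\R^n$ respectively, and satisfy
$$
S=PSP,\qquad u=Pu,\qquad E\int_0^T(|XS|^2+|u|^2)dt<\infty .
$$

\begin{thm}\label{adapted}
For each control, the solution of
\begin{equation}\label{eta}
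d\eta=X'(\eta)dB+b'(\eta)dt+X(S\,dB+u\,dt),\qquad\eta_0=0,
\end{equation}
is an admissible vector field, and
$$
\Div(\eta)=\int_0^T\la u,dB\ra .
$$
Conversely, every adapted admissible vector field with $E\sup_t|\eta_t|^2<\infty$ solves (\ref{eta}) for exactly one control.
\end{thm}

\pf Suppose first that $S$ and $u$ are bounded. Let $x^\epsilon$ be the solution of (\ref{sde}) driven by $w^\epsilon=\int e^{\epsilon S}dw+\epsilon\int u\,dt$. By the theorems of L\'evy and Girsanov, $w^\epsilon$ is a Wiener process under the density
$$
\mathcal M^\epsilon=\exp\Big(-\epsilon\int\la u,e^{\epsilon S}dw\ra-\frac{\epsilon^2}2\int|u|^2dt\Big).
$$
Thus $x^\epsilon$ stays in $M$ and $E[\Phi(x^\epsilon)\mathcal M^\epsilon]=E[\Phi]$. By Gronwall's lemma, $(x^\epsilon-x)/\epsilon$ converges in $L^2$ to the solution of
$$
dy=X'(y)dw+b'(y)dt+X(S\,dw+u\,dt),\qquad y_0=0 .
$$
Hence $y_t\in T_{x_t}M$ and $E[y\Phi]=E[\Phi\int\la u,dB\ra]$. Both properties pass to $\Pi y$, which solves (\ref{eta}) by Lemma \ref{filter}(b). For a general control, use $S1_{\{|S|\le K\}}$ and $u1_{\{|u|\le K\}}$ and let $K\to\infty$. The fields and their divergences converge in $L^2$.

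Conversely, let $\eta$ be adapted and admissible. Its divergence has mean zero, so it equals $\int\la u,dB\ra$ by Lemma \ref{filter}(a). After subtracting the field with control $(0,u)$, we may assume $\Div(\eta)=0$.

Let $\mathcal G$ be the generator of $x$, and put $m_t=\phi(x_t)-\int_0^t\mathcal G\phi(x_r)dr$ for smooth $\phi$. Take $s<t$ and a test function $\Phi$ involving only times up to $s$. Approximation by Riemann sums shows that (\ref{ibp}) holds for $\Phi(m_t-m_s)$. Since $\eta\Phi$ is $\mathcal X_s$-measurable, $E[(\eta\Phi)(m_t-m_s)]=0$. Therefore $E[\Phi(\eta m_t-\eta m_s)]=0$, that is,
$$
\phi'(\eta_t)-\int_0^t(\mathcal G\phi)'(\eta_r)dr\quad\text{is an $\mathcal X_t$-martingale.}
$$
Taking for $\phi$ the coordinates of $\R^N$ and using Lemma \ref{filter}(a) gives
$$
d\eta=\Sigma\,dB+b'(\eta)dt
$$
with $\Sigma=\Sigma P$ square-integrable. Taking products of two coordinates and comparing with It\^o's formula gives
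$$
\Sigma X^*+X\Sigma^*=X'(\eta)X^*+XX'(\eta)^* .
$$
So $Q=\Sigma-X'(\eta)P$ satisfies $Q=QP$ and $QX^*=-XQ^*$. Put $S=X^+Q$. Then $S=PSP$ and
$$
Q=QX^*(X^+)^*=-XS^* .
$$
Multiplying by $X^+$ gives $S=-S^*$. Hence $Q=XS$, which is (\ref{eta}). The control is unique because $\eta$ determines $XS$ and $Xu$, and $X$ is injective on the range of $P$. \eop

\noindent{\bf Remark}. The fields with $S=0$ are those of \cite{ELL,Ust}, and the use of rotations is due to Driver \cite{Driver}. The new part of Theorem \ref{adapted} is that the list is exhaustive.

\section{Anticipating vector fields}

\noindent{\it 4.A The main theorem}\par\smallskip\noindent
Throughout this section $X$ has constant rank on $M$, and $V$ is arbitrary. Fix a smooth function $\Gamma$ on $M$ with values in the $n\times N$ matrices, such that $P\Gamma=\Gamma$. Let $U$ be the invertible matrix process defined column by column by
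$$
dU=X'(U)dB+b'(U)dt+X\Gamma U\,dt,\qquad U_0=I .
$$
For $u\in L^2(\gamma;H)$, {\it not necessarily adapted}, set
\begin{equation}\label{etau}
\eta^u_t=U_t\int_0^tU_s^{-1}X(x_s)u_s\,ds .
\end{equation}
For $h\in H$, the process $\eta^h$ solves (\ref{eta}) with control $(0,Ph+\Gamma\eta^h)$. It is therefore tangent to $M$, and by pathwise linearity and continuity so is every $\eta^u$. We have $\eta^u\Phi=\la\nabla\Phi,u\ra_H$, where
\begin{equation}\label{grad}
\nabla_s\Phi=\sum_{l:\,t_l>s}X(x_s)^*(U_{t_l}U_s^{-1})^*\partial_l\phi .
\end{equation}
Call $u$ {\it elementary} if it is a finite sum $\sum\Phi_lh_l$ with $\Phi_l\in\Cy$ and $h_l\in H$. By Theorem \ref{adapted}, $\eta^u$ is then admissible, with
\begin{equation}\label{elem}
\Div(\eta^u)=\sum_l\Big(\Phi_l\int_0^T\la h_l+\Gamma\eta^{h_l},dB\ra-\eta^{h_l}\Phi_l\Big).
\end{equation}
The elementary $u$ are dense in $L^2(\gamma;H)$, so $\nabla$ is closable. Let $\D\subset L^2(\gamma)$ be the domain of its closure.

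\begin{thm}\label{main}
Suppose that $X$ has constant rank.

(i) Let $u\in L^2(\gamma;H)$. The field $\eta^u$ is admissible if and only if there are elementary $u_j\to u$ in $L^2(\gamma;H)$ whose divergences (\ref{elem}) converge in $L^2(\gamma)$. Their limit is then $\Div(\eta^u)$.

(ii) Let $f\in L^2(\gamma)$ and $g\in L^2(\gamma;H)$ satisfy $E[f\Div(\eta^u)]=E\la g,u\ra$ for all elementary $u$. Then $f\in\D$ and $\nabla f=g$.

(iii) For $\Phi\in\Cy$ the field $\eta^{\nabla\Phi}$ is admissible, and the operator
$$
L\Phi=-\Div(\eta^{\nabla\Phi}),\qquad\Phi\in\Cy,
$$
is essentially self-adjoint in $L^2(\gamma)$.
\end{thm}

\noindent{\bf Remarks}

\noindent 1. The choice $\Gamma=0$ gives the damped gradient, and $-L$ is then the operator $d^*d$ of \cite{EL}. Part (iii) implies its Markov uniqueness. The condition $(M_0)$ used in \cite{EL} is not needed.

\smallskip\noindent 2. Extend $P$ off $M$ as a symmetric matrix, and put
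$$
G(\eta)=P'(\eta)P-PP'(\eta)\in so(n).
$$
Bell's fields \cite[Theorems 3.1 and 3.4]{Bell}, for which $V=0$, are those with lift $h\,dt+G(\eta)\circ dw$. The It\^o correction of the last term is linear in $\eta$, with a coefficient smooth in $x$. Take $\Gamma$ to be $P$ times this coefficient. By identity (\ref{cancel}) below, Bell's fields are then exactly the $\eta^h$, $h\in H$.

\smallskip\noindent 3. Part (i) concerns fields of the form (\ref{etau}). We make no claim about anticipating fields of infinite energy.

\sub{4.B Lifting the operator to the Wiener space}
A {\it kernel} is a family $a^i_{st}=(A^i_{st},v^i_{st})\in\mathfrak e$, $1\le i\le n$, which belongs to $\Sm$, is $\mathcal F_t$-measurable, and vanishes for $t\le s$. Write $a^i_s$ for the process $t\mapsto a^i_{st}$. For a random variable $F\in\Sm$ and an $\R^n$-valued process $h\in\Sm$, define
\begin{gather*}
\nabla^i_sF=D_{s,i}F+R_{a^i_s}F,\qquad
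\delta^ah=\delta h-\sum_i\int_0^TR_{a^i_s}h^i_s\,ds,\\
\zeta^i_s=\int_s^T\la v^i_{st},dw_t\ra,\qquad
\nabla^*h=\delta^ah+\la\zeta,h\ra,\qquad c^a_t=-\delta^a(a_{\cdot\,t}).
\end{gather*}
Here $D_{s,i}$ is the $i$th component of $D_s$. The process $c^a$ is adapted and $\mathfrak e$-valued. Lemma \ref{R} gives
\begin{equation}\label{adj}
E\la\nabla F,h\ra=E[F\nabla^*h],\qquad\delta^a(Fh)=F\delta^ah-\la\nabla F,h\ra .
\end{equation}
If $h$ is adapted, put $a^h_t=(A^h_t,v^h_t)=\sum_i\int_0^ta^i_{st}h^i_s\,ds$. Then
\begin{equation}\label{fub}
\la\nabla F,h\ra=R_{a^h+(0,h)}F,\qquad\delta^ah=\int\la h,dw\ra,\qquad\nabla^*h=\int\la h+v^h,dw\ra .
\end{equation}
The first identity holds for trigonometric polynomials by the stochastic Fubini theorem, and extends by density. The second holds because $R_{a^i_s}h^i_s=0$. The third follows from the first by duality.

We shall use the kernel
\begin{equation}\label{kernel}
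a^i_{st}=1_{\{s<t\}}\sum_{\nu=1}^N\alpha^\nu_t\beta^{\nu,i}_s,\qquad
\alpha^\nu=\big(G(Ue_\nu),\Gamma Ue_\nu\big),\qquad\beta^\nu=X^*(U^{-1})^*e_\nu ,
\end{equation}
where $(e_\nu)$ is the standard basis of $\R^N$. It belongs to $\Sm$, since $(x,U,U^{-1})$ is triangular.

\begin{lem}\label{lift}
For the kernel (\ref{kernel}), the operator $\nabla$ agrees with (\ref{grad}) on $\Cy$. Moreover, there are a triangular process $z$, with $w$ among its components, and smooth functions $a,c$ such that
$$
a_{st}=1_{\{s<t\}}a(z_s,z_t),\qquad c^a_t=c(z_t).
$$
\end{lem}

\pf Let $\eta$ be tangent to $M$. Differentiating $P^2=P$ and $X=XP$ gives $PP'(\eta)P=0$ and $X'(\eta)=X'(\eta)P+XP'(\eta)$. Thus $XG(\eta)=-XP'(\eta)$, and
\begin{equation}\label{cancel}
X'(\eta)+XG(\eta)=X'(\eta)P .
\end{equation}
For bounded $h\in H$ we have $a^h=(G(\eta^h),\Gamma\eta^h)$. By (\ref{fub}) and Lemma \ref{R}, the process $y_t=\la\nabla x_t,h\ra$ solves
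$$
dy=X'(y)dw+b'(y)dt+X\big(G(\eta^h)dw+(h+\Gamma\eta^h)dt\big).
$$
By (\ref{cancel}), $\eta^h$ solves the same equation. So $y=\eta^h$, which proves the first assertion.

Next, (\ref{adj}) and (\ref{fub}) give
$$
c^a_t=\sum_\nu\Big(\la\nabla\alpha^\nu_t,\beta^\nu\ra-\alpha^\nu_t\int_0^t\la\beta^\nu,dw\ra\Big).
$$
The first term is the derivative of $\alpha^\nu$, as a function of $(x,U)$, in the direction $y^\nu_t=\la\nabla(x_t,U_t),\beta^\nu\ra$. By (\ref{fub}) and Lemma \ref{R}, $y^\nu$ solves the linearization of the equation for $(x,U)$, with forcing terms. These are tempered functions of $x,U,U^{-1}$ and the integrals $\int_0^t\la\beta^\nu,\beta^{\nu'}\ra ds$. Adjoin to $(x,U,U^{-1},w)$ these integrals, then the integrals $\int_0^t\la\beta^\nu,dw\ra$, then the $x$-components of the $y^\nu$, and finally their $U$-components. The resulting process $z$ is triangular. \eop

With this kernel we {\it define} $L=-\nabla^*\nabla$ on $\Sm$. We check in 4.E that it extends the operator of Theorem \ref{main}. It is continuous on $\Sm$, symmetric and non-positive, and
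\begin{equation}\label{leib}
L(F_1F_2)=F_1LF_2+F_2LF_1+2\la\nabla F_1,\nabla F_2\ra .
\end{equation}

\sub{4.C A dimension-free estimate}
Given any kernel $a$, an adapted $\mathfrak e$-valued $c\in\Sm$ and an $\R^n$-valued process $\lambda\in\Sm$, put
$$
\A[a,c,\lambda]F=-\delta^a\nabla F+R_{c-c^a}F-\la\lambda,\nabla F\ra ,
$$
where $\nabla$ is formed with $a$. By Lemma \ref{S}, this is a finite sum of continuous multilinear expressions in $a,c,\lambda,F$. Its value on an event depends only on the values of its arguments on that event. For the kernel (\ref{kernel}),
\begin{equation}\label{AL}
\A[a,c^a,\lambda]F=LF+\la\zeta-\lambda,\nabla F\ra .
\end{equation}

\begin{prop}\label{heat}
Let $z$ solve $dz=\sigma(z)dw+\sigma_0(z)dt$, with $C_b^\infty$ coefficients, a deterministic initial value, and $w$ among its components. Let $a_{st}=1_{\{s<t\}}a(z_s,z_t)$ and $c_t=c(z_t)$, with $a,c\in C^\infty_b$. Let $\lambda=\sum\psi_lh_l$ be as in Lemma \ref{S}(d), let $\varphi$ be a trigonometric polynomial with $|\varphi|\le1$, and let $\Theta>0$.

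Then there is a sequence $F_m\in C^1([0,\Theta];\Sm)$ with $F_m(0)=\varphi$, $|F_m|\le1$ and
$$
\sup_{\theta\le\Theta}\big\|\partial_\theta F_m-\A[a,c,\lambda]F_m\big\|_2\longrightarrow0 .
$$
\end{prop}

\pf {\it Step 1: discretization}. Divide $[0,T]$ into intervals $I_1,\dots,I_m$ of length $\tau=T/m$. Here $m$ is a power of $2$, so large that all step functions occurring in $\varphi$ and $\lambda$ are constant on these intervals. Let $\sqrt\tau\,\xi_k$ be the increment of $w$ over $I_k$. In this proof $z_k$ denotes the Euler approximation
\begin{equation}\label{euler}
z_k=z_{k-1}+\sqrt\tau\,\sigma(z_{k-1})\xi_k+\tau\sigma_0(z_{k-1}).
\end{equation}
For $s\in I_j$ and $t\in I_k$, put
$$
a^m_{st}=1_{\{j<k\}}a(z_{j-1},z_{k-1}),\qquad c^m_t=c(z_{k-1})=:(\hat A_k,\hat v_k),
$$
and let $\A_m=\A[a^m,c^m,\lambda]$.

Index the coordinates of $\xi\in\R^{nm}$ by $\mu=(j,i)$. Set $e_\mu=\tau^{-1/2}1_{I_j}e_i\in H$, $\lambda_\mu=\la\lambda,e_\mu\ra$, and
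\begin{gather*}
(A^\mu_k,v^\mu_k)=\sqrt\tau\,1_{\{j<k\}}a^i(z_{j-1},z_{k-1}),\\
Z_\mu=\frac\partial{\partial\xi_\mu}+\sum_k\Big\la A^\mu_k\xi_k+\sqrt\tau\,v^\mu_k,\frac\partial{\partial\xi_k}\Big\ra .
\end{gather*}
For the kernel $a^m$ and a tempered function $F(\xi)$, we have
$$
\nabla F=\sum_\mu(Z_\mu F)e_\mu,\qquad\delta^{a^m}(Fe_\mu)=(\xi_\mu-Z_\mu)F .
$$
Consequently
$$
\A_m=\sum_\mu(Z_\mu-\xi_\mu-\lambda_\mu)Z_\mu+R_{c^m-c^{a^m}},
$$
and $c^{a^m}=\sum_\mu(Z_\mu-\xi_\mu)(A^\mu_k,v^\mu_k)$ on $I_k$. When $\A_m$ is applied to $\xi_k$, the terms involving $c^{a^m}$ cancel. It follows that $\A_m+\sum\lambda_\mu Z_\mu$ is the generator of the diffusion
\begin{equation}\label{sheet}
\begin{split}
d\xi_k={}&\sqrt2\,dy_k-\xi_k\,d\theta+(\hat A_k\xi_k+\sqrt\tau\,\hat v_k)d\theta\\
&+\sum_\mu(\sqrt2\,dy_\mu+A^\mu_k\,d\theta)(A^\mu_k\xi_k+\sqrt\tau\,v^\mu_k).
\end{split}
\end{equation}
Here $y=(y_1,\dots,y_m)$ is a Wiener process in $\R^{nm}$ with coordinates $y_\mu$, independent of $w$, and $\xi(0)$ is the original Gaussian vector. We write $z_k(\theta)$ for (\ref{euler}) evaluated at $\xi(\theta)$.

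The equation for $\xi_k$ is affine in $\xi_k$. Its coefficients are bounded tempered functions of $\xi_1,\dots,\xi_{k-1}$. By induction on $k$, the solution exists for all $\theta$ and is smooth in $\xi(0)$, and the moments of its derivatives grow at most polynomially in $\xi(0)$. Define
\begin{gather*}
\mathcal M(\theta)=\exp\Big(-\frac1{\sqrt2}\sum_\mu\int_0^\theta\lambda_\mu(\xi(r))\,dy_\mu(r)-\frac14\int_0^\theta|\lambda(\xi(r))|_H^2\,dr\Big),\\
F_m(\theta)=E\big[\varphi(\xi(\theta))\mathcal M(\theta)\,\big|\,\xi(0)\big].
\end{gather*}
Since $\lambda$ is bounded, Girsanov's theorem applies. Thus $F_m(\theta)$ is a tempered function of $\xi(0)$ with $|F_m|\le1$, and it solves the backward equation $\partial_\theta F_m=\A_mF_m$.

\smallskip
{\it Step 2: solution of (\ref{sheet})}. Define $O_k$ by $O_k(0)=I$ and
\begin{equation}\label{O}
dO_k=\Big(\sqrt2\sum_\mu A^\mu_k\,dy_\mu+\Big(\hat A_k+\sum_\mu(A^\mu_k)^2\Big)d\theta\Big)O_k .
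\end{equation}
The matrices $A^\mu_k$ and $\hat A_k$ are skew-symmetric, so It\^o's formula shows that $O_k$ is orthogonal. It has no bracket with $y_k$. Variation of constants gives $\xi_k=\bar\xi_k+\sqrt\tau\,O_kq_k$, where
\begin{align}
\bar\xi_k(\theta)&=O_k(\theta)\Big(e^{-\theta}\xi_k(0)+\sqrt2\int_0^\theta e^{r-\theta}O_k(r)^*dy_k(r)\Big),\notag\\
q_k(\theta)&=\int_0^\theta e^{r-\theta}O_k^*\Big(\sqrt2\sum_\mu v^\mu_k\,dy_\mu+\Big(\hat v_k-\sum_\mu A^\mu_kv^\mu_k\Big)dr\Big).\label{q}
\end{align}
Therefore
\begin{equation}\label{z}
z_k=z_0+\sqrt\tau\sum_{j\le k}\sigma(z_{j-1})\bar\xi_j+\tau\sum_{j\le k}\big(\sigma(z_{j-1})O_jq_j+\sigma_0(z_{j-1})\big).
\end{equation}
From now on, constants are independent of $m$, $k$ and $\theta\le\Theta$. There are $nT/\tau$ indices $\mu$, so $\sum_\mu(|A^\mu_k|^2+|v^\mu_k|^2)\le C$. The stochastic integral in (\ref{q}) thus has bounded quadratic variation, and
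\begin{equation}\label{gauss}
\|q_k(\theta)\|_\rho\le C\sqrt\rho,\qquad \rho\ge2 .
\end{equation}
Let $\mathcal H_j$ be generated by $\xi_l(0)$ and the entire paths $y_l$, for $l\le j$. The processes $z_{j-1}$, $O_j$, $q_j$ and their derivatives in $\xi(0)$ are $\mathcal H_{j-1}$-measurable. For fixed $\theta$,
\begin{equation}\label{md}
\sigma(z_{j-1}(\theta))\bar\xi_j(\theta)=Q_j(0)\xi_j(0)+\sqrt2\int_0^\theta Q_j(r)\,dy_j(r),
\end{equation}
where $Q_j(r)=e^{r-\theta}\sigma(z_{j-1}(\theta))O_j(\theta)O_j(r)^*$. Given $\mathcal H_{j-1}$, the integral is a Wiener integral, so (\ref{md}) is conditionally a centred Gaussian vector.

\smallskip
{\it Step 3: derivatives}. Let $\partial$ be a product of $d$ operators of the form $\tau^{-1/2}\partial/\partial\xi_\mu(0)$. We claim that, uniformly in the choice of the factors,
\begin{equation}\label{claim}
\|\partial z_k(\theta)\|_p+\|\partial O_k(\theta)\|_p+\|\partial q_k(\theta)\|_p\le C(d,p).
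\end{equation}
We use Burkholder's inequality for martingale differences in the form
$$
\Big\|\sum\Delta_j\Big\|_p\le C_p\Big(\sum\|\Delta_j\|_p^2\Big)^{1/2},\qquad p\ge2 .
$$
Together with (\ref{z})--(\ref{md}), it proves the claim for $d=0$.

Let $d\ge1$, and assume the claim for all lower orders and all exponents. Fix $p_0\ge2$. The constants below are uniform for exponents in $[p_0,2p_0]$. Put
$$
f_p(k)=1+\max_{j\le k}\,\sup_{\theta\le\Theta}\|\partial z_j(\theta)\|_p .
$$
In the chain and product rules, terms containing only derivatives of order less than $d$ are bounded by the induction hypothesis. Hence
$$
\|\partial(A^\mu_k,v^\mu_k)\|_p\le C\sqrt\tau f_p(k-1),\qquad\|\partial(\hat A_k,\hat v_k)\|_p\le Cf_p(k-1).
$$
Apply $\partial$ to (\ref{O}) and (\ref{q}). Every derivative of order $d$ is multiplied by a bounded factor, because $O_k$ is orthogonal. The Burkholder--Davis--Gundy and Minkowski inequalities and Gronwall's lemma in $\theta$ give
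\begin{equation}\label{Oq}
\|\partial O_k(\theta)\|_p+\|\partial q_k(\theta)\|_p\le Cf_p(k-1).
\end{equation}
In particular $\|\partial Q_j(r)\|_p\le Cf_p(j-1)$.

Now apply $\partial$ to (\ref{md}). The terms in which all of $\partial$ falls on $Q_j$ are $\mathcal H_j$-martingale differences, with $L^p$ norm at most $Cf_p(j-1)$. In the other terms one factor of $\partial$ falls on $\xi_j(0)$. These occur for at most $d$ values of $j$ and are $O(\tau^{-1/2})$ in $L^p$, so they contribute $O(1)$ to $\partial z_k$.

In the last sum in (\ref{z}), the only term not bounded by $Cf_p(j-1)$ is $\partial\big(\sigma(z_{j-1})O_j\big)q_j$. If $1/p=1/p'+1/\rho$ and $p'\le2p_0$, then (\ref{gauss}) bounds its $L^p$ norm by $C\sqrt\rho f_{p'}(j-1)$. Altogether,
$$
f_p(k)\le C+C\Big(\tau\sum_{j<k}f_p(j)^2\Big)^{1/2}+C\sqrt\rho\;\tau\sum_{j<k}f_{p'}(j).
$$
The last term is nondecreasing in $k$. Squaring and applying the discrete Gronwall lemma, we obtain
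\begin{equation}\label{iter}
f_p(k)\le C+C\sqrt\rho\;\tau\sum_{0\le j<k}f_{p'}(j).
\end{equation}
Iterate (\ref{iter}) from $p=p_0$, taking $\rho=\rho_l=6p_0l^{3/2}$ at the $l$th step. Since $\sum1/\rho_l<1/(2p_0)$, the exponents stay in $[p_0,2p_0]$. There are at most $m^l/l!$ chains $k>j_1>\dots>j_l\ge0$, and none when $l>m$. Thus
$$
f_{p_0}(k)\le C\sum_{l\ge0}\frac{(CT)^l(\rho_1\cdots \rho_l)^{1/2}}{l!}
=C\sum_{l\ge0}\frac{(CT\sqrt{6p_0})^l}{(l!)^{1/4}}<\infty .
$$
With (\ref{Oq}), this proves (\ref{claim}).

\smallskip
{\it Step 4: conclusion}. For a function of $\xi(0)$, the components of $D^d_s$ are exactly the operators $\partial$. The functions $\varphi$ and $\psi_l$ are fixed $C_b^\infty$ functions of a fixed number of the $z_k$, since $w$ is a component of $z$. By (\ref{claim}), $\partial\varphi(\xi(\theta))$ and $\partial\log\mathcal M(\theta)$ are bounded in every $L^p$. So is $\mathcal M(\theta)$. Hence the $F_m(\theta)$ form a bounded subset of $\Sm$.

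The case $\theta=0$ of (\ref{claim}) shows that $a^m$ and $c^m$ are bounded in $\Sm$. They converge to $a$ and $c$ in $L^2$, by convergence of the Euler scheme, and therefore in $\Sm$. Continuity and multilinearity now give $(\A_m-\A[a,c,\lambda])F_m(\theta)\to0$, uniformly in $\theta$. \eop

\sub{4.D Self-adjointness on the Wiener space}
We return to the kernel (\ref{kernel}). Its coefficients are unbounded, and the drift $\zeta$ anticipates. An energy estimate for bounded solutions handles both points.

\begin{thm}\label{flat}
If $f$ is a square-integrable Wiener functional and $E[f(1-L)F]=0$ for all $F\in\Sm$, then $f=0$.
\end{thm}

\pf Take $z$ from Lemma \ref{lift} and $\Lambda$ from Lemma \ref{cut}. Choose $\chi_0\in C_c^\infty(-1,1)$ with $0\le\chi_0\le1$ and $\chi_0(0)=1$. For $K>0$ put
$$
\chi=\chi_0(\Lambda/K),\qquad\Omega_K=\{\Lambda<K\}.
$$
Then $\chi$ and $\nabla\chi$ vanish off $\Omega_K$, and $\chi\to1$ in $\Sm$ as $K\to\infty$.

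On $\Omega_K$ the path $z$ stays in a fixed ball. Outside a larger ball, cut off the functions $a,c$ and the coefficients of $z$, leaving the equation for the component $w$ unchanged. The new data satisfy the hypotheses of Proposition \ref{heat}. By pathwise uniqueness they agree with the old data on $\Omega_K$.

Fix $\lambda,\varphi,\Theta$ as in that proposition, and write $F=F_m$ and $\kappa=\zeta-\lambda$. Locality and (\ref{AL}) give
\begin{equation}\label{approx}
\partial_\theta F=LF+\la\kappa,\nabla F\ra+\epsilon_m\quad\text{on }\Omega_K,\qquad\sup_\theta\|\epsilon_m\|_2\to0 .
\end{equation}
Put $\omega=\chi\kappa-2\nabla\chi$ and $\psi=|\omega|_H^2$. Then $\psi$ belongs to $\Sm$ and vanishes off $\Omega_K$. By (\ref{leib}),
\begin{equation}\label{comm}
(\partial_\theta-L)(\chi F)=\la\omega,\nabla F\ra-FL\chi+\chi\epsilon_m .
\end{equation}
On $\Omega_K$, equations (\ref{leib}) and (\ref{approx}) also give
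$$
2|\nabla F|^2=(L-\partial_\theta)F^2+2F\la\kappa,\nabla F\ra+2F\epsilon_m .
$$
Since $|F|\le1$, it follows that $|\nabla F|^2\le(L-\partial_\theta)F^2+|\kappa|^2+2|\epsilon_m|$ there. Multiply by $\psi$, integrate, and use the symmetry of $L$:
$$
\limsup_m\int_0^\Theta E\big[\psi|\nabla F|^2\big]d\theta\le J:=\Theta\|L\psi\|_1+\|\psi\|_1+\Theta E\big[\psi|\kappa|^2\big].
$$
The hypothesis on $f$ implies
$$
\frac d{d\theta}\big(e^{-\theta}E[f\chi F]\big)=e^{-\theta}E\big[f(\partial_\theta-L)(\chi F)\big].
$$
Integrate over $[0,\Theta]$, insert (\ref{comm}), and let $m\to\infty$. We find
$$
|E[f\chi\varphi]|\le\|f\|_2\big(e^{-\Theta}+(\Theta J)^{1/2}+\Theta\|L\chi\|_2\big).
$$
Now let $K\to\infty$ and let $\lambda\to\zeta$ in $\Sm$, as Lemma \ref{S}(d) permits. Then $\kappa$, $\psi$ and $L\chi$ tend to zero in $\Sm$, so $J\to0$. Finally let $\Theta\to\infty$. We obtain $E[f\varphi]=0$ for every trigonometric polynomial, whence $f=0$. \eop

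\sub{4.E Proof of Theorem \ref{main}}
Let $\Sm_x$ be the closure of $\Cy$ in $\Sm$. It consists of $x$-measurable variables and is stable under tempered functions. Call an adapted process {\it regular} if it is a continuous map from $[0,T]$ to $\Sm_x$. By (\ref{tri}) and Lemma \ref{S}(b), $x$ is regular.

If $y$ is regular, the Riemann sums for $\int y\,dt$ and $\int y\,dx$ converge in $\Sm$ by Lemma \ref{S}(a), so these integrals are regular. Because $X^+$ is smooth, (\ref{B}) shows that $\int y\,dB$ is regular too. This has two consequences.

First, by Lemma \ref{filter}(c),
\begin{equation}\label{Pi}
\Pi\varphi\in\Sm_x\quad\text{for every trigonometric polynomial }\varphi .
\end{equation}
Second, $U$ and $U^{-1}$ are regular. Indeed, they solve linear equations driven by $B$ and $t$, with coefficients smooth in $x$. The Picard iterates are regular, satisfy the first bound in (\ref{tri}) uniformly, and converge in $L^2$ uniformly in $t$.

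It follows from (\ref{grad}) that, for $\Phi\in\Cy$, the process $\nabla\Phi$ is the limit in $\Sm$ of elementary $u_j$ built from step functions. By (\ref{elem}), (\ref{adj}) and (\ref{fub}), we have $\Div(\eta^{u_j})=\nabla^*(Pu_j)$. Since $P\nabla\Phi=\nabla\Phi$,
\begin{equation}\label{limit}
u_j\to\nabla\Phi,\qquad\Div(\eta^{u_j})\to\nabla^*\nabla\Phi=-L\Phi\qquad\text{in }L^2 .
\end{equation}
Thus $L\Phi$ is $x$-measurable and $\eta^{\nabla\Phi}$ is admissible with divergence $-L\Phi$. The two definitions of $L$ agree on $\Cy$.

\smallskip
(iii) As $L$ is symmetric and non-positive, it suffices to show that $(1-L)\Cy$ is dense in $L^2(\gamma)$. Let $f\in L^2(\gamma)$ be orthogonal to it, and hence to $(1-L)\Sm_x$. For a trigonometric polynomial $\varphi$, the variable $L\Pi\varphi$ is $x$-measurable by (\ref{Pi}). Also
$$
E[\Phi\,L\Pi\varphi]=E[\varphi\,L\Phi]=E[\Phi\,L\varphi],\qquad\Phi\in\Cy .
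$$
So $L\Pi\varphi=\Pi L\varphi$, and $E[f(1-L)\varphi]=E[f(1-L)\Pi\varphi]=0$. Lemma \ref{S}(d) and Theorem \ref{flat} give $f=0$.

\smallskip
(ii) By (\ref{limit}), $-E[fL\Phi]=E\la g,\nabla\Phi\ra$ for $\Phi\in\Cy$. The Riesz representation theorem gives $f_0\in\D$ with
$$
E[f_0\Phi+\la\nabla f_0,\nabla\Phi\ra]=E[f\Phi+\la g,\nabla\Phi\ra],\qquad\Phi\in\Cy .
$$
This says that $f-f_0$ is orthogonal to $(1-L)\Cy$, so $f=f_0$. Then $g-\nabla f$ is orthogonal to all elementary $u$, and therefore vanishes.

\smallskip
(i) The pairs $(u,\Div(\eta^u))$ with $\eta^u$ admissible form a closed subspace of $L^2(\gamma;H)\times L^2(\gamma)$. Suppose $(g,-f)$ is orthogonal to the elementary pairs. By (ii) it is a limit of pairs $(\nabla\Phi,-\Phi)$, so it is orthogonal to the whole subspace. Hence the elementary pairs are dense in that subspace. \eop

\sub{4.F Two consequences}
Taking $\Gamma=0$, we can enlarge the class of test functions in (\ref{ibp}).

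\begin{cor}
Let $\Gamma=0$, and let $f\in L^2(\gamma)$ have a square-integrable Malliavin derivative as a function of $w$. Then $f\in\D$ and $\nabla f=\Pi Df$. In particular, $E\la Df,u\ra=E[f\Div(\eta^u)]$ for every admissible $\eta^u$.
\end{cor}

\pf By Lemma \ref{filter}(b), $\eta^h_t=\Pi\la Dx_t,h\ra$ for $h\in H$. So (\ref{elem}) reads $\Div(\eta^u)=\Pi\delta u$ for elementary $u$. Apply Theorem \ref{main}(ii) with $g=\Pi Df$. \eop

Now let $x$ be Brownian motion on a compact Riemannian manifold, and let $/\!/_t$ denote Levi-Civita parallel translation along $x$. The Ornstein--Uhlenbeck operator of Driver and R\"ockner \cite{DR} is the operator associated with the form
\begin{equation}\label{DRform}
\mathcal E(\Phi,\Phi)=E\int_0^T\Big|\sum_{l:\,t_l>s}/\!/_{t_l}^{-1}\operatorname{grad}_l\phi\Big|^2ds .
\end{equation}

\begin{cor}
On the path space of any compact Riemannian manifold without boundary, the Ornstein--Uhlenbeck operator is essentially self-adjoint on the smooth cylindrical functions.
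\end{cor}

\pf Embed $M$ isometrically, let $X(x)$ be the orthogonal projection onto $T_xM$, and take $V=0$. Then $x$ is Brownian motion. For $\Gamma=0$, the restriction of $U$ to $T_oM$ is the damped parallel translation \cite{EY,ELL}, whose covariant derivative along $x$ is $-\frac12\operatorname{Ric}(U)$. The choice $\Gamma=\frac12\operatorname{Ric}\circ P$ cancels this term, so that $U_t=/\!/_t$ on $T_oM$. By (\ref{grad}), $E|\nabla\Phi|^2$ is then the form (\ref{DRform}). Apply Theorem \ref{main}(iii). \eop

\section{Diffusion coefficients of variable rank}

Theorem \ref{adapted} needs no rank hypothesis, and for $\Gamma=0$ the statement of Theorem \ref{main} makes sense without one. We close by showing that it can then be false.

\medskip\noindent{\bf Example 5.1}\quad
On the torus $M=\R^2/(2\pi{\bf Z})^2$, take $o=0$, $V=0$ and
$$
X_1=\frac\partial{\partial x^1},\qquad X_2=\sin x^1\,\frac\partial{\partial x^2}.
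$$
These fields are analytic, and $X_1,X_2,[X_1,X_2]$ span $TM$. Modulo $2\pi$, the solution is $x^1=w_1$, $x^2=\int\sin w_1\,dw_2$. Since $P(x_t)=I$ for almost every $t$, we have $B=w$, so every Wiener functional is a function of $x$. With $\Gamma=0$, we have $\nabla=D$ on $\Cy$ and $\Div(\eta^u)=\delta u$ for elementary $u$.

Define
$$
k=\frac2T1_{[0,T/2]}e_1,\qquad Y=\int_{T/2}^T1_{\{w_1(t)>0\}}dw_2(t),\qquad u=Yk .
$$
For $F\in\Sm$ put
$$
\ell(F)=E[FY\delta k]-E\la DF,u\ra=E[Y\delta(Fk)].
$$
This functional is continuous for the norm $\|F\|_2+\|DF\|_2$. By duality between $D$ and the It\^o integral,
\begin{equation}\label{ell}
\ell(F)=\int_{T/2}^TE\big[1_{\{w_1(t)>0\}}\,\delta\big((D_{t,2}F)k\big)\big]dt .
\end{equation}

If $F\in\Cy$, then $D_{t,2}F$ is $\sin w_1(t)$ times a test function. The function $1_{\{r>0\}}\sin r$ is Lipschitz, so the indicator in (\ref{ell}) can be moved inside $\delta$. Hence $\ell$ vanishes on $\Cy$. In other words, $\eta^u$ is admissible with divergence $Y\delta k$. On the other hand,
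$$
\ell(w_2(T))=\int_{T/2}^TE[1_{\{w_1(t)>0\}}\delta k]\,dt=\int_{T/2}^T\frac{dt}{\sqrt{2\pi t}}>0 .
$$

If $u$ were a limit of elementary fields with convergent divergences, then $\ell$ would vanish on all of $\Sm$. So assertion (i) of Theorem \ref{main} fails. The function $w_2(T)$ satisfies the hypothesis of (ii), but it is not in $\D$, since $\ell$ vanishes there. So (ii) fails. Finally, $L$ is the restriction to $\Cy$ of the self-adjoint operator $-\delta D$. If $\Cy$ were a core for this operator, then $w_2(T)$ would lie in $\D$. So (iii) fails as well.

\end{document}
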